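\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\fg}{\mathfrak g}
\newcommand{\sH}{\mathsf H}
\newcommand{\sX}{\mathsf X}
\newcommand{\sY}{\mathsf Y}
\newcommand{\sr}{\mathsf r}
\newcommand{\eps}{\varepsilon}
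\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Fl}{Flux}

\title{Geodesic Necks of Harmonic Maps from Degenerating Riemann Surfaces: Existence, Homogeneity and the Morse Index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Harmonic maps of bounded energy from degenerating Riemann surfaces converge to harmonic maps and bubbles joined by geodesics. We determine, for every closed target, which geodesic segments occur. A segment is the limit of a separating collar if and only if it is orthogonal to all Killing fields, and every segment is the limit of a non-separating collar. This follows from a gluing theorem which needs no nondegeneracy hypothesis and which also produces necks of infinite length with any prescribed loss of energy.

As a consequence, the no-neck property along separating collars holds if and only if the target is homogeneous. The same is true of the energy identity and, when the fundamental group is finite, of the boundedness of the Morse index. This settles a question of Da Lio, Rivi\`ere and Schlagenhauf. We also characterize the targets for which a bound on the Morse index implies the energy identity.
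\end{abstract}

\tableofcontents

\section{Introduction}

Let $\cN$ be a closed connected smooth Riemannian manifold of dimension $n\ge1$, isometrically embedded in a Euclidean space. Harmonic maps from a closed Riemann surface $\Sigma$ into $\cN$ are the critical points of
\[
E(u)=\frac12\int_\Sigma|du|^2 .
\]
When the conformal structure is fixed, a sequence of harmonic maps of bounded energy subconverges to a bubble tree. No energy is lost, the images of the components touch \cite{Par}, and the Morse index plus the nullity is upper semicontinuous \cite{Yin,DGR}.

When the conformal structure degenerates, the collars around the collapsing geodesics converge to geodesics of $\cN$. These may have positive or infinite length, and they may carry energy \cite{Par,CT,Zhu,CLW} and Morse index \cite{LLW,DRS}. Much less is known in the converse direction. The examples with nontrivial necks that we are aware of either factor through a geodesic \cite{Par,Zhu,DRS} or come from energy minimization \cite{CT}. The general gluing construction of \cite{Wan}, for two maps whose images meet, leaves a finite-dimensional obstruction. This paper addresses the question:
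\begin{center}
\emph{Which geodesics of a given target occur as necks of harmonic maps from closed surfaces?}
\end{center}

\medskip\noindent\textbf{Degenerating Riemann Surfaces.}
Let $u_k:\Sigma_k\to\cN$ be harmonic maps of bounded energy from closed Riemann surfaces of a fixed genus $g\ge2$. We recall the decomposition of \cite{Par,Zhu}. After passing to a subsequence, $\Sigma_k$ contains finitely many disjoint conformal cylinders $[0,T_k^j]\times S^1$ with $T^j_k\to\infty$, called \emph{necks}. Here $S^1=\R/2\pi\Z$. Writing $P_k^{j,\rho}=[\rho,T_k^j-\rho]\times S^1$, one has
\begin{equation}\label{eq:neck}
\lim_{\rho\to\infty}\limsup_{k\to\infty}\|\nabla u_k\|_{L^\infty(P_k^{j,\rho})}=0 .
\end{equation}
For each $\rho$, the complement of the $P_k^{j,\rho}$, with a suitable conformal metric, converges smoothly together with the map. The limits are the base map $u_\infty$ and the bubbles. By a \emph{bounded sequence} we always mean a sequence for which this subsequence has been taken. The length of a neck and the energy lost in it are
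\[
\Lambda^j=\lim_{\rho\to\infty}\limsup_{k\to\infty}\frac1{2\pi}\int_{P_k^{j,\rho}}|\partial_tu_k|,
\qquad
\mathsf e^j=\lim_{\rho\to\infty}\limsup_{k\to\infty}E(u_k;P_k^{j,\rho}).
\]
The \emph{no-neck property} means that all $\Lambda^j$ vanish, and the \emph{energy identity} means that all $\mathsf e^j$ vanish. A neck \emph{converges} to a geodesic segment $\gamma:[0,1]\to\cN$ if $u_k(T^j_ks,\theta)\to\gamma(s)$ in $C^1_{\rm loc}((0,1)\times S^1)$.

A bounded sequence is of \emph{compact type} if every collapsing geodesic of the hyperbolic metric separates $\Sigma_k$, that is, is homologically trivial. All its necks then separate, since the core of a neck is either contractible or isotopic to a collapsing geodesic.

\medskip\noindent\textbf{The Morse Index.}
The index $\Ind(u)$ of a harmonic map is the index of the quadratic form
\begin{equation}\label{eq:Q}
Q_u(\phi)=\int_\Sigma|\nabla\phi|^2-\sum_i\big\langle\Rm(\phi,du(e_i))du(e_i),\phi\big\rangle
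\end{equation}
on sections of $u^*T\cN$, where $(e_i)$ is an orthonormal frame. We write $\Ind^*(u)$ for the index plus the nullity. For geodesic segments both are taken with fixed endpoints. Extending \cite{DGR}, Da Lio, Rivi\`ere and Schlagenhauf obtained the following result, whose proof they give in detail for one collar without bubbles.

\begin{theorem}[\cite{DRS}]\label{thm:DRS}
If the necks have finite length and converge to the geodesics $\gamma^j$, and if $v^i$ are the bubbles, then for large $k$
\[
\Ind^*(u_k)\le\Ind^*(u_\infty)+\sum_i\Ind^*(v^i)+\sum_j\Ind^*(\gamma^j).
\]
\end{theorem}

They expect the neck at a homologically trivial collapsing geodesic to be a point when $\cN$ is a round sphere. They pose as an open problem whether this is so for general simply connected targets. Our first result identifies all the targets with this property. Recall that $\cN$ is \emph{homogeneous} if its isometry group is transitive.

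\begin{theorem}\label{thm:A}
The following are equivalent.
\begin{enumerate}
\item[(i)] $\cN$ is homogeneous.
\item[(ii)] Every bounded sequence of compact type has the no-neck property.
\item[(iii)] Every bounded sequence of compact type has necks of finite length.
\item[(iv)] Every bounded sequence of compact type satisfies the energy identity.
\end{enumerate}
If $\pi_1(\cN)$ is finite, they are also equivalent to:
\begin{enumerate}
\item[(v)] Every bounded sequence of compact type has bounded Morse index.
\end{enumerate}
\end{theorem}

Simple connectivity is therefore not the relevant condition. Properties (ii)--(v) hold for round spheres, and all of them fail for every metric of nonconstant curvature on $S^2$, however close to a round one. The implications starting from (i) are the easier ones. They rest on conservation laws, in the tradition of \cite{Hel}; see \cite{DL} for a recent use of vanishing flux in neck analysis. The converse implications need an existence theory, which we describe next.

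\medskip\noindent\textbf{Existence of Necks.}
Let $G$ be the identity component of the isometry group of $\cN$, and let $\fg$ be the space of Killing fields. A geodesic $\gamma$ has a \emph{momentum} $\mu(\gamma)\in\fg^*$, given by
\[
\mu(\gamma)(X)=\langle\dot\gamma(s),X(\gamma(s))\rangle ,
\]
which does not depend on $s$. We call $\gamma$ \emph{horizontal} if $\mu(\gamma)=0$.

\begin{theorem}\label{thm:B}
Let $\gamma:[0,1]\to\cN$ be a nonconstant geodesic segment.
\begin{enumerate}
\item $\gamma$ is the limit of a separating neck of a bounded sequence if and only if it is horizontal.
\item $\gamma$ is always the limit of a non-separating neck of a bounded sequence.
\end{enumerate}
The sequences can be chosen of any genus $g\ge g_0(\cN)$, with exactly one collapsing geodesic and without bubbles.
\end{theorem}

Both theorems follow from a gluing theorem, which also allows several necks and infinite lengths. Let $\Gamma$ be a finite connected oriented graph with at least one edge; loops and multiple edges are allowed. A family of geodesics $\gamma_e:\R\to\cN$ indexed by the edges is \emph{balanced} if it satisfies Kirchhoff's law
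\begin{equation}\label{eq:K}
\sum_{e\text{ starts at }v}\mu(\gamma_e)=\sum_{e\text{ ends at }v}\mu(\gamma_e)\qquad\text{at every vertex }v .
\end{equation}
It is \emph{regular} if one of the following holds:
\begin{enumerate}
\item[(a)] for each edge $e$ that is not a loop, no nonzero Killing field vanishes identically along $\gamma_e$;
\item[(b)] $\Gamma$ has two vertices and one edge, and the geodesic meets a principal orbit of $G$.
\end{enumerate}
If $\cN$ has no nonzero Killing fields, every family is balanced and regular. On a cylinder $[0,T]\times S^1$ we write $t_*=\min(t,T-t)$.

\begin{theorem}\label{thm:C}
Fix $\Gamma$, numbers $\ell_e\ge1$ and a genus $g\ge g_0(\cN,\Gamma)$. Let $(\gamma_e)$ be balanced and regular, and let $\eps_k\to0$ and $T_k$ be positive numbers with $\inf_k\eps_kT_k>0$. For large $k$ there are closed Riemann surfaces $\Sigma_k$ of genus $g$ and harmonic maps $u_k:\Sigma_k\to\cN$ with the following properties.
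\begin{enumerate}
\item $\Sigma_k$ consists of compact connected surfaces $\Sigma_k^v$ of genus at least two, joined according to $\Gamma$ by cylinders $[0,\ell_eT_k]\times S^1$. The $\Sigma_k^v$, their conformal metrics and the restrictions of $u_k$ lie in a $C^\infty$-precompact family.
\item On the cylinder of the edge $e$, for all $i\ge0$,
\begin{equation}\label{eq:main}
\big|\nabla^i\big(u_k(t,\theta)-\gamma_e(\eps_kt)\big)\big|\le C_i\,e^{-c\,t_*}.
\end{equation}
\end{enumerate}
The precompact family and the constants $c>0$ and $C_i$ depend only on $\cN$, $\Gamma$, $(\ell_e)$ and $g$.
\end{theorem}

Condition \eqref{eq:K} is necessary, as we recall in Section~\ref{sec:flux}. If $\eps_k^2T_k$ is bounded, a subsequence of $(u_k)$ is a bounded sequence without bubbles whose necks are the given cylinders. For one edge, $\ell_e=1$ and a geodesic of unit speed, \eqref{eq:main} gives
\begin{equation}\label{eq:loss}
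\Lambda=\limsup_k\eps_kT_k,\qquad \mathsf e=\pi\limsup_k\eps_k^2T_k .
\end{equation}
So any amount of energy can be lost. No assumption is made on conjugate points.

Li, Liu and Wang \cite{LLW} proved that bounded index implies finite neck length, and hence the energy identity, when $\cN$ has positive Ricci curvature. Theorem~\ref{thm:C} gives the optimal hypothesis.

\begin{theorem}\label{thm:D}
The following are equivalent.
\begin{enumerate}
\item[(i)] Every nonconstant geodesic $\R\to\cN$ has a pair of conjugate points.
\item[(ii)] Every bounded sequence with bounded Morse index has necks of finite length.
\item[(iii)] Every bounded sequence with bounded Morse index satisfies the energy identity.
\end{enumerate}
\end{theorem}

The implication (i)$\Rightarrow$(ii) is the argument of \cite{LLW}. The new part is (iii)$\Rightarrow$(i).

\medskip
The difficulty in Theorem~\ref{thm:C} is that a neck pulls on the maps to which it is attached, and every Jacobi field of these maps is a potential obstruction. We use the conformal structure of the domain to remove all obstructions except those coming from $\fg$. First we find in $\cN$ a finite net of short geodesics under tension whose only infinitesimal isometric motions are Killing fields. This uses the convex duality of the theory of tensegrity frameworks \cite{RW}. We then thicken the net to a harmonic map from a closed surface, for which the moduli of the tubes play the role of the tensions. This step is modelled on gluing constructions along balanced graphs \cite{Kap} and on the analysis of graph-like manifolds \cite{EP}. The resulting maps can absorb any small forces of total momentum zero, and we join them by long cylinders. One obstruction remains: the two sides of a separating neck can be rotated against each other by the isometries that fix the geodesic. We remove it by a finite-dimensional variational argument, applied to a functional of both the map and the conformal structure.

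\begin{remark}
The genus $g_0$ comes from a compactness argument, and we do not determine its least value. We prescribe the necks, but not the base map. For graphs with several edges we do not treat families that violate (a).
\end{remark}

Section~\ref{sec:collar} contains the estimates on necks that hold for all bounded sequences. In Section~\ref{sec:thick} we construct the maps on the thick part. Section~\ref{sec:gap} establishes a spectral gap on the glued surface, and Section~\ref{sec:proofs} completes the proofs. The Appendix collects the facts on horizontal geodesics that we use.

\section{Collar Analysis}\label{sec:collar}

\subsection{The Flux through a Neck}\label{sec:flux}

Let $\tau(u)$ be the tension field of a smooth map $u$. For $X\in\fg$ the antisymmetry of $\nabla X$ gives
\begin{equation}\label{eq:noether}
\operatorname{div}\langle du,X\circ u\rangle=\langle\tau(u),X\circ u\rangle .
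\end{equation}
If $u$ is harmonic, its flux through a cylinder,
\[
\Fl(u)(X)=\int_{\{t\}\times S^1}\langle\partial_tu,X\circ u\rangle\,d\theta ,
\]
is thus independent of $t$, and the outward fluxes through the boundary of a compact subsurface add up to zero. In particular the flux through a separating neck vanishes. If $u_k(s/\eps_k,\theta)\to\gamma(s)$ in $C^1$ near some value of $s$, then
\begin{equation}\label{eq:fluxlim}
\eps_k^{-1}\Fl(u_k)\to2\pi\mu(\gamma).
\end{equation}
This shows that \eqref{eq:K} is necessary in Theorem~\ref{thm:C}, and that limits of separating necks are horizontal.

\subsection{Pointwise Control in the Necks}

The first estimate below is classical, see \cite{Par,Zhu}.

\begin{lemma}\label{lem:decay}
There are $\delta_0,C>0$ such that every harmonic map $u:[0,T]\times S^1\to\cN$ with $|\nabla u|\le\delta\le\delta_0$ satisfies
\[
|\partial_\theta u|+|\nabla\partial_\theta u|\le C\delta e^{-t_*/2}\qquad\text{for }t_*\ge1 .
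\]
If $\cN$ is homogeneous and $\Fl(u)=0$, then also $|\nabla u|\le C\delta e^{-t_*/2}$.
\end{lemma}

\begin{proof}
Let $f(t)=\int_{S^1}|u_\theta|^2$. The vector $\Delta u$ is normal to $\cN$ and has size $O(\delta^2)$, while the normal part of $u_{\theta\theta}$ is $O(|u_\theta|^2)$. Hence
\[
f''=2\int_{S^1}\big(|u_{t\theta}|^2+|u_{\theta\theta}|^2-u_{\theta\theta}\cdot\Delta u\big)\ge(2-C\delta^2)f\ge f .
\]
By the maximum principle $f\le C\delta^2e^{-t_*}$. The map $u_\theta$ solves a linear elliptic system with bounded coefficients, so interior estimates give the first claim.

If the flux vanishes, the function $\langle u_t,X\circ u\rangle$ has a zero on each circle. Its $\theta$-derivative is $O(\delta e^{-t_*/2}|X|)$, so the function itself obeys this bound. On a homogeneous manifold the Killing fields span every tangent space, and the second claim follows.
\end{proof}

By Lemma~\ref{lem:decay}, $E(u)\le\frac\delta2\int|\partial_tu|+C\delta^2$ on such a cylinder. With \eqref{eq:neck} this gives
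\begin{equation}\label{eq:finite}
\Lambda^j<\infty\quad\Longrightarrow\quad\mathsf e^j=0 .
\end{equation}

\subsection{Contribution of the Necks to the Morse Index}

\begin{lemma}\label{lem:lower}
Suppose that on a neck the maps $v_k(s,\theta)=u_k(t_k+s/\eps_k,\theta)$ converge in $C^1_{\rm loc}((a,b)\times S^1)$ to a geodesic $\gamma(s)$, and that $\eps_k^{-1}\partial_\theta v_k\to0$ locally uniformly. Then
\[
\liminf_k\Ind(u_k)\ge\Ind(\gamma|_{[a,b]}).
\]
\end{lemma}

\begin{proof}
Let $V$ be a smooth field along $\gamma$ with compact support in $(a,b)$. Let $\phi_k$ be the orthogonal projection of $V(\eps_k(t-t_k))$ to $T_{u_k}\cN$. A change of variables shows that $\eps_k^{-1}Q_{u_k}(\phi_k)$ converges to $2\pi$ times the index form of $\gamma$ at $V$. The convergence is uniform on the unit sphere of any finite-dimensional space of such fields.
\end{proof}

\begin{lemma}\label{lem:upper}
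Let $(u_k)$ be a bounded sequence. Suppose that on each neck
\[
|u_k-\gamma_k(t)|+|\nabla(u_k-\gamma_k(t))|\le Ce^{-ct_*},
\]
where the $\gamma_k:\R\to\cN$ are geodesics without conjugate points, possibly constant, whose speeds $\eps_k$ tend to zero. Then $\Ind^*(u_k)$ is bounded.
\end{lemma}

\begin{proof}
Along $\gamma_k$ the Riccati equation $\mathsf U'+\mathsf U^2+\Rm(\cdot,\dot\gamma_k)\dot\gamma_k=0$ has a symmetric solution on $\R$ with $|\mathsf U|\le C\eps_k$, see \cite{Ebe}. For a constant geodesic take $\mathsf U=0$. One has
\[
|\nabla_t\phi|^2-\langle\Rm(\phi,\dot\gamma_k)\dot\gamma_k,\phi\rangle=|\nabla_t\phi-\mathsf U\phi|^2+\partial_t\langle\mathsf U\phi,\phi\rangle .
\]
On $P=P_k^{j,\rho}$, with $\rho$ large, identify sections along $u_k$ and along $\gamma_k$ by parallel transport. Put $\mathcal I=\int_P|\nabla_t\phi-\mathsf U\phi|^2+|\partial_\theta\phi|^2$. The contribution of $P$ to $Q_{u_k}(\phi)$ is at least
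\[
\tfrac12\mathcal I-C\int_Pe^{-ct_*}|\phi|^2-C\eps_k\int_{\partial P}|\phi|^2 .
\]
Impose the $2n$ conditions that the angular mean $\bar\phi$ vanish at both ends of $P$. The Gronwall and Poincar\'e inequalities give
\[
|\bar\phi(t)|^2\le Ct_*e^{C\eps_kt_*}\mathcal I,\qquad\|\phi-\bar\phi\|_{W^{1,2}(P)}^2\le C\mathcal I .
\]
For a fixed large $\rho$ and large $k$, the contribution of $P$ is therefore at least $\mathcal I/4$. It is positive unless $\phi=0$ on $P$.

On the complement of the $P_k^{j,\rho}$ the metrics and maps converge smoothly. The contribution of this region is thus positive definite on a subspace of bounded codimension, by the Neumann eigenvalue expansion. Hence so is $Q_{u_k}$.
\end{proof}

\section{Construction of the Thick Part}\label{sec:thick}

\subsection{Framework}

Let $h_\lambda$, $\lambda\in\R^q$, be a smooth family of metrics on a surface $S$. We always assume that they have the same area form and agree outside a compact set. Norms are taken with respect to $h_0$, and $\|\cdot\|_2$ is the $L^2$ norm. We fix an $\operatorname{Ad}$-invariant Euclidean norm on $\fg$.

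For a smooth map $U:S\to\cN$ and a small section $\xi$ of $U^*T\cN$, write
\[
d(\exp_U\xi)=\mathsf a\,dU+\mathsf b\,\nabla\xi .
\]
The linear maps $\mathsf a,\mathsf b$ depend smoothly on $\xi\in T\cN$ and are the identity at $\xi=0$. The $L^2$ gradient of $\xi\mapsto E(\exp_U\xi,h_\lambda)$ is
\[
\cG_U(\xi,\lambda)=-\mathsf b^*\tau_{h_\lambda}(\exp_U\xi).
\]
The energy density is a quadratic form in $Z=(dU,\nabla\xi)$. Therefore
\begin{equation}\label{eq:structure}
\int\langle\cG_U,\phi\rangle=\int P_1(Z,\nabla\phi)+P_2(Z,Z,\phi),\qquad
\cG_U=P_3(\nabla Z)+P_4(Z,Z)+P_5(Z).
\end{equation}
Here the $P_i$ are multilinear, with coefficients that are smooth functions of $\xi$, $h_\lambda$ and $\nabla h_\lambda$, and $P_5=0$ where the metric does not vary.

The differential of $\cG_U$ at the origin is $(\xi,\lambda)\mapsto\cL_U\xi+B_U\lambda$. Here $\cL_U$ is the self-adjoint operator of the form \eqref{eq:Q}, whether or not $U$ is harmonic, and
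\begin{equation}\label{eq:B}
\lambda\cdot B_U^*\phi=\int\Big(\frac d{ds}\Big|_{s=0}h_{s\lambda}^{ij}\Big)\langle\partial_iU,\nabla_j\phi\rangle .
\end{equation}
For $X\in\fg$, the equivariance of $\tau$ and the antisymmetry of $\nabla X$ give
\begin{equation}\label{eq:killing}
\cL_U(X\circ U)=-\nabla_{\tau(U)}X,\qquad\text{and the integrand of \eqref{eq:B} vanishes for }\phi=X\circ U .
\end{equation}

Given a function $\psi\ge0$ in $C_c^\infty(S)$, we add an unknown $X\in\fg$ and put
\[
\cF_U(\xi,\lambda,X)=\cG_U(\xi,\lambda)+\psi\,\mathsf b^*X(\exp_U\xi),\qquad
\cD_U(\xi,\lambda,X)=\cL_U\xi+B_U\lambda+\psi\,X\circ U .
\]
A zero of $\cF_U$ is a map $u=\exp_U\xi$ with $\tau_{h_\lambda}(u)=\psi\,X\circ u$. In our applications \eqref{eq:noether} will force $X=0$. The differential of $\cF_U$ at such a zero is $\cD_u$, computed at the metric $h_\lambda$, up to the isomorphisms $\mathsf b$ and $\mathsf b^*$. Once a harmonic map has been found, we translate the parameter so that it is harmonic for $\lambda=0$.

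We use the following standard form of the implicit function theorem.

\begin{lemma}\label{lem:newton}
Let $F$ be a $C^1$ map between Banach spaces, defined on $\bar B_r(y_0)$. Let $D$ be a bounded operator with a right inverse $D'$ of norm at most $K$. Assume that $\|dF-D\|\le1/(2K)$ on the ball and that $\|F(y_0)\|\le r/(2K)$. Then $F$ has a zero $y$ with $\|y-y_0\|\le2K\|F(y_0)\|$, and $dF(y)$ is onto. If $D$ is invertible, then so is $dF(y)$, and $y$ is the only zero in the ball.
\end{lemma}

Indeed, $f\mapsto f-F(y_0+D'f)$ is a contraction of the ball of radius $2\|F(y_0)\|$.

\subsection{Rigid Geodesic Nets}

Let $r$ be the injectivity radius of $\cN$. Consider a finite family $(p_a)_{a\in A}$ of points of $\cN$, with repetitions allowed. When $0<\dist(p_a,p_b)<r$, we join $a$ and $b$ by a \emph{cable}, namely the shortest geodesic $\sigma_{ab}:[0,1]\to\cN$ from $p_a$ to $p_b$. For $V=(V_a)$ with $V_a\in T_{p_a}\cN$, put
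\[
D_{ab}V=\langle V_b,\dot\sigma_{ab}(1)\rangle-\langle V_a,\dot\sigma_{ab}(0)\rangle .
\]
This is the first variation of half the squared length of the cable. It is symmetric in $a,b$, and it vanishes when $V$ is the restriction of a Killing field.

\begin{lemma}\label{lem:net}
There is $\delta>0$ such that for every $\delta$-dense family the graph of cables is connected and the following hold.
\begin{enumerate}
\item If $D_{ab}V\ge0$ for all cables, then $V_a=X(p_a)$ for a unique $X\in\fg$.
\item There are weights $c_{ab}=c_{ba}>0$ such that $\sum_bc_{ab}\,\dot\sigma_{ab}(0)=0$ for every $a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Connectedness is clear for small $\delta$. So is the uniqueness in 1, since $\fg$ is finite-dimensional.

Suppose that existence in 1 fails for fields $V^j$ on families that become dense. Subtracting a Killing field and rescaling, we may assume
\begin{equation}\label{eq:normal}
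1=\max_a|V^j_a|\le\max_a|V_a^j-X(p^j_a)|\qquad\text{for all }X\in\fg .
\end{equation}
A subsequence of the finite sets $\{V_a^j\}\subset T\cN$ converges in the Hausdorff sense to a compact set $\cV$. All its fibres $\cV_p$ are nonempty. Put $t=r/3$. For every unit speed geodesic $\gamma$ we have
\begin{equation}\label{eq:mono}
\langle y,\dot\gamma(s)\rangle\le\langle y',\dot\gamma(s')\rangle
\qquad\text{if }-t\le s<s'\le t,\quad y\in\cV_{\gamma(s)},\quad y'\in\cV_{\gamma(s')} .
\end{equation}

\medskip\noindent\textbf{Claim.} $\cV$ is the graph of a Killing field.

For a unit vector $\zeta\in T_p\cN$ let $f(\zeta)=\max_{y\in\cV_p}\langle y,\zeta\rangle$. This function is bounded and upper semicontinuous. If $\varphi_t$ is the geodesic flow, then $f\circ\varphi_{-t}\le f\circ\varphi_t$ by \eqref{eq:mono}. The two sides have the same Liouville integral, so they agree almost everywhere. Thus, for a dense set of initial vectors $\dot\gamma(0)$, equality holds in \eqref{eq:mono} for $s=-t$, $s'=t$ and some $y,y'$. By the compactness of $\cV$ this is true for all initial vectors.

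It now follows from \eqref{eq:mono} that $\langle y,\dot\gamma(s)\rangle$ takes a single value for $|s|<t$ and $y\in\cV_{\gamma(s)}$. As $\gamma$ is arbitrary, $\cV$ is the graph of a vector field $X$, and $\langle X,\dot\gamma\rangle$ is constant along every geodesic. Given $p$, choose nearby points $q_1,\dots,q_n$ in independent directions. For $x$ near $p$ the equations
\[
\langle X(x),\exp_x^{-1}q_i\rangle=-\langle X(q_i),\exp_{q_i}^{-1}x\rangle
\]
determine $X(x)$ and show that $X$ is smooth. Then $\langle\nabla_\zeta X,\zeta\rangle=0$ for all $\zeta$, which proves the claim.

\medskip
The claim gives $\max_a|V_a^j-X(p_a^j)|\to0$, in contradiction with \eqref{eq:normal}. This proves 1.

By 1, the range of $V\mapsto(D_{ab}V)$ meets the closed positive orthant only at the origin. Separating this range from the standard simplex, we find a vector $(c_{ab})$ with positive entries that is orthogonal to the range. This is 2.
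\end{proof}

\subsection{Unobstructed Harmonic Maps}

\begin{proposition}\label{prop:anchor}
For each $d\ge1$ there is $g_1(\cN,d)\ge2$ with the following property. Given $g\ge g_1$ and $p_1,\dots,p_d\in\cN$, there are a closed oriented surface $S$ of genus $g$, distinct points $x_1,\dots,x_d\in S$, a family $h_\lambda$, a function $\psi$ and a harmonic map $u:(S,h_0)\to\cN$ such that:
\begin{enumerate}
\item $u(x_\nu)=p_\nu$, and near the $x_\nu$ we have $h_\lambda=h_0$ and $\psi=0$;
\item $\int\psi|X\circ u|^2>0$ for $X\in\fg\setminus\{0\}$;
\item $\cD_u$ maps $\{\xi\in W^{2,2}:\xi(x_\nu)=0\text{ for all }\nu\}\times\R^q\times\fg$ onto $L^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Add $p_1,\dots,p_d$, with new indices $1,\dots,d$, to a fixed $\delta$-dense family, and apply Lemma~\ref{lem:net}. The first Betti number of the graph of cables is bounded in terms of $\cN$ and $d$. Replacing a cable by two copies of half its weight raises this number by one. So we may assume that it equals $g$.

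Number the cables $\sigma_1,\dots,\sigma_q$. Reparametrize $\sigma_i$ affinely on $[0,l_i]$, where $1/l_i$ is its weight. The outgoing velocities at each vertex now add up to zero.

For each $a\in A$ fix a compact surface $C_a$ of genus zero with one boundary circle for each cable at $a$. Give it a metric that is a product with $S^1$ near the boundary. For large $R$, join these surfaces by cylinders $[0,Rl_i]\times S^1$ to form a closed oriented surface $S$ of genus $g$. Constants below are independent of $R$.

Fix interior points $x_\nu\in C_\nu$. Fix smooth functions $\psi_a\ge0$ of integral one, supported in the interior of $C_a$ away from the $x_\nu$, and put $\psi=R^{-1}\sum_a\psi_a$. Fix a nonzero $\chi\ge0$ in $C_c^\infty(0,1)$. On the $i$-th cylinder let
\[
h_\lambda=e^{2\lambda_i\chi(t/Rl_i)}dt^2+e^{-2\lambda_i\chi(t/Rl_i)}d\theta^2 .
\]

Choose a smooth function $\varrho$ with $0\le\varrho(t)\le t$, which vanishes near $0$ and equals $t$ for $t\ge1$. Define $U=p_a$ on $C_a$. On the half of the $i$-th cylinder next to $C_a$, with $t$ and $\sigma_i$ oriented away from $a$, define $U=\sigma_i(\varrho(t)/R)$. The bundle $U^*T\cN$ is flat. We trivialize it near each $C_a$ and along each cylinder by parallel transport. We use the norms
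\begin{gather*}
\|\phi\|_\sH^2=R^{-1}\|\phi\|_2^2+R\|\nabla\phi\|_2^2,\qquad
\|\xi\|_\sX=\|\xi\|_\sH+R^{1/2}\|\nabla^2\xi\|_2,\\
\|f\|_\sY=R\sup_{\|\phi\|_\sH\le1}\int\langle f,\phi\rangle+R^{1/2}\|f\|_2 ,
\end{gather*}
and we denote by $\sH,\sX,\sY$ the spaces $W^{1,2},W^{2,2},L^2$ with these norms.

\medskip\noindent\textbf{Claim 1.} We have $\|\cF_U(0)\|_\sY\le CR^{-1/2}$. The first two derivatives of $\cF_U:\sX\times\R^q\times\fg\to\sY$ are bounded by $C$ on a ball of fixed radius.

On the unit collars next to $C_a$ we have $\tau(U)=R^{-1}\varrho''\dot\sigma_i$, and elsewhere $\tau(U)=0$. Since $\int\varrho''=1$ and the velocities balance, $\tau(U)$ has integral zero over the union of $C_a$ and its collars. The Poincar\'e inequality there gives
\[
\int\langle\tau(U),\phi\rangle\le CR^{-1}\|\nabla\phi\|_2\le CR^{-3/2}\|\phi\|_\sH .
\]
Together with $\|\tau(U)\|_2\le C/R$, this proves the first assertion.

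Cover $S$, with bounded overlap, by sets $\Omega$ that are either unit cylinders or a surface $C_a$ with its collars. The one-dimensional Sobolev inequality in the variable $t/R$, and the Poincar\'e inequality near $C_a$, give $\|\phi\|_{L^2(\Omega)}\le C\|\phi\|_\sH$. Hence $\|\xi\|_\infty\le C\|\xi\|_\sX$. Using $W^{1,2}(\Omega)\subset L^4(\Omega)$ and summing over $\Omega$, we also get
\[
\int|Z||Z'||\phi|\le C\|Z\|_{W^{1,2}}\|Z'\|_{W^{1,2}}\|\phi\|_\sH,\qquad
\big\||Z||Z'|\big\|_2\le C\|Z\|_{W^{1,2}}\|Z'\|_{W^{1,2}} .
\]
Moreover
\[
\int|Z||\nabla\phi|\le R^{-1/2}\|Z\|_2\|\phi\|_\sH,\quad
\|dU\|_{W^{1,2}}\le CR^{-1/2},\quad
\|\nabla\xi\|_{W^{1,2}}\le CR^{-1/2}\|\xi\|_\sX .
\]
These inequalities bound each term of \eqref{eq:structure} in $\sY$. A derivative in the direction $(\dot\xi,\dot\lambda)$ either replaces a factor $Z$ by $\nabla\dot\xi$ or inserts a factor bounded by $\|\dot\xi\|_\infty+|\dot\lambda|$. So the same bounds apply to the derivatives. The term containing $\psi$ has size $O(1/R)$ and is supported in the $C_a$, so it is bounded in $\sY$ together with its derivatives. This proves Claim 1.

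\medskip
For $y\in T_{p_a}\cN$, let $\zeta_a(y)$ be the parallel extension of $y$, multiplied by a cutoff function. The cutoff equals $1$ on $C_a$ and decreases to $0$ on the first third of each adjacent cylinder, with $j$-th derivatives $O(R^{-j})$. Then $\|\zeta_a(y)\|_\sX\le C|y|$. Let
\[
\sH_0=\Big\{\xi\in\sH:\int\psi_\nu\xi=0\text{ for }\nu=1,\dots,d\Big\}.
\]

\noindent\textbf{Claim 2.} For large $R$, the operator $R\,\cD_U:\sH_0\times\R^q\times\fg\to\sH^*$ has a right inverse of norm at most $C$.

It suffices to bound the adjoint from below. If this fails, there are $R\to\infty$ and $\phi_R$ with $\|\phi_R\|_\sH=1$ such that
\begin{equation}\label{eq:three}
\sup_{\xi\in\sH_0,\ \|\xi\|_\sH\le1}R\,Q_U(\phi_R,\xi)\to0,\qquad RB_U^*\phi_R\to0,\qquad
\sum_a\Big\langle\int\psi_a\phi_R,X(p_a)\Big\rangle\to0
\end{equation}
for all $X\in\fg$. On the $i$-th cylinder the angular means $\bar\phi_R$, as functions of $s=t/R$, are bounded in $W^{1,2}(0,l_i)$. A subsequence converges weakly and uniformly to a field $J_i$ along $\sigma_i$. We may also assume $\int\psi_a\phi_R\to V_a$. Since $\|\nabla\phi_R\|_2\to0$, the Poincar\'e and trace inequalities on $C_a$ show that the boundary values of the $J_i$ are the corresponding $V_a$.

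Test the first condition in \eqref{eq:three} with sections that depend only on $s$ and have compact support in $(0,l_i)$. This shows that $J_i$ is a Jacobi field, so $\langle\dot\sigma_i,J_i'\rangle$ is constant. By \eqref{eq:B},
\[
R(B_U^*\phi_R)_i\to-4\pi\int_0^{l_i}\chi(s/l_i)\langle\dot\sigma_i,J_i'\rangle\,ds ,
\]
so the constant is zero. Therefore $D_{ab}V=0$ for all cables, and $V$ is the restriction of a Killing field. The third condition in \eqref{eq:three} gives $V=0$. The cables are shorter than the injectivity radius, so all $J_i$ vanish.

On the cylinders $\|\phi_R-\bar\phi_R\|_2\le\|\nabla\phi_R\|_2$. It follows that $R^{-1}\|\phi_R\|_2^2\to0$. The section $\phi_R-\sum_\nu\zeta_\nu(\int\psi_\nu\phi_R)$ lies in $\sH_0$ and differs from $\phi_R$ by $o(1)$ in $\sH$. Using it in \eqref{eq:three}, and recalling that $|dU|\le C/R$, we get
\[
R\|\nabla\phi_R\|_2^2\le CR^{-1}\|\phi_R\|_2^2+o(1)\to0 .
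\]
This contradicts $\|\phi_R\|_\sH=1$ and proves Claim 2.

\medskip
Let $f\in\sY$, and solve $\cD_U(\xi,\lambda,X)=f$ by Claim 2. The equation gives $\|\nabla^*\nabla\xi\|_2\le CR^{-1/2}\|f\|_\sY$. The Bochner formula gives $\|\nabla^2\xi\|_2\le C(\|\nabla^*\nabla\xi\|_2+\|\nabla\xi\|_2)$. Hence $\|\xi\|_\sX\le C\|f\|_\sY$. Since $\int\psi_\nu\xi=0$,
\[
|\xi(x_\nu)|\le C\|\nabla\xi\|_{W^{1,2}(C_\nu)}\le CR^{-1/2}\|f\|_\sY .
\]
Replacing $\xi$ by $\xi-\sum_\nu\zeta_\nu(\xi(x_\nu))$ thus changes $\cD_U(\xi,\lambda,X)$ by $O(R^{-1/2})\|f\|_\sY$. By a Neumann series, $\cD_U$ has a uniformly bounded right inverse whose first component vanishes at the $x_\nu$.

Fix a large $R$. By Claim 1 and Lemma~\ref{lem:newton}, $\cF_U$ has a zero $(\xi,\lambda,X)$ of norm $O(R^{-1/2})$ with $\xi(x_\nu)=0$. The map $u=\exp_U\xi$ is smooth by elliptic regularity. It is uniformly close to $p_a$ on $C_a$, so assertion 2 follows from the uniqueness in Lemma~\ref{lem:net}. Integrating \eqref{eq:noether} gives $\int\psi|X\circ u|^2=0$. Hence $X=0$ and $u$ is harmonic. Assertion 3 is the surjectivity in Lemma~\ref{lem:newton}.
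\end{proof}

\subsection{Opening Cylindrical Ends}

On a surface with ends $[0,\infty)\times S^1$, extend the coordinate $t$ by zero to the rest of the surface. Let $L^2_\alpha$ and $W^{2,2}_\alpha$ be the spaces with norms $\|e^{\alpha t}f\|_2$ and $\sum_{i\le2}\|e^{\alpha t}\nabla^i\xi\|_2$. For $z\in T\cN$ let $\gamma_z$ be the geodesic with $\dot\gamma_z(0)=z$.

\begin{proposition}\label{prop:cap}
Fix $d\ge1$, $g\ge g_1(\cN,d)$ and $\beta\in(0,1/2)$. There is $\eps_0>0$ with the following property. Let $z_1,\dots,z_d\in T\cN$ satisfy
\[
|z_\nu|\le\eps_0,\qquad\sum_\nu\mu(\gamma_{z_\nu})=0 .
\]
Then there are a surface $\dot S$ of genus $g$ with $d$ cylindrical ends, a family $h_\lambda$ and a function $\psi$ with $h_\lambda=h_0$ and $\psi=0$ on the ends, and a harmonic map $w:(\dot S,h_0)\to\cN$ such that:
\begin{enumerate}
\item $\|w\|_{C^i}\le C_i$, and on the $\nu$-th end $w=\exp_{\gamma_{z_\nu}(t)}\xi$ for $t\ge1$, with $|\nabla^i\xi|\le C_ie^{-t/2}$;
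\item $\int\psi|X\circ w|^2\ge|X|^2/C$ for all $X\in\fg$;
\item $\cD_w:W^{2,2}_\beta\times\R^q\times\fg\to L^2_\beta$ has a right inverse of norm at most $C$.
\end{enumerate}
The constants are independent of $(z_\nu)$. Up to a bounded translation of $\lambda$, the data $(\dot S,h_\lambda,\psi)$ belong to a finite list.
\end{proposition}

\begin{proof}
Since $\cN^d$ is compact, it suffices to treat $z=(z_\nu)$ near a tuple $z^0$ of zero vectors at points $p_1,\dots,p_d$. Take $u:S\to\cN$ from Proposition~\ref{prop:anchor} and let $\dot S=S\setminus\{x_1,\dots,x_d\}$. Change the metric conformally near the $x_\nu$, so that small punctured discs become cylindrical ends. We take the discs so small that $u$ maps them to small neighbourhoods of the $p_\nu$.

For $0<\alpha<1$ the operator $\cL_u:W^{2,2}_\alpha\to L^2_\alpha$ is Fredholm \cite{LM}, because on the ends it is asymptotic to $-\partial_t^2-\partial_\theta^2$, whose indicial roots are the integers. So $\cD_u$ has closed range in $L^2_\alpha$. This range contains every smooth section of compact support. Indeed, the solution given by Proposition~\ref{prop:anchor} is smooth on $S$ and vanishes at the $x_\nu$, so it decays like $e^{-t}$ with its derivatives. Therefore $\cD_u$ is onto for every $\alpha\in(0,1)$.

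Let $U_z$ be equal to $u$ off the ends and to $\gamma_{z_\nu}(t)$ for $t\ge1$ on the $\nu$-th end. In between, interpolate in normal coordinates at $p_\nu$. Identify $U_z^*T\cN$ with $U_{z^0}^*T\cN$ by bundle isometries that are parallel for $t\ge2$ and tend smoothly to the identity on compact sets as $z\to z^0$. Write $u=\exp_{U_{z^0}}\xi^0$ and $y^0=(\xi^0,0,0)$. We regard $\cF_z=\cF_{U_z}$ as a map from a neighbourhood of $y^0$ in $W^{2,2}_{1/2}\times\R^q\times\fg$ to $L^2_{1/2}$.

For $t\ge2$ we have $\cF_z=-\mathsf b^*\mathsf b\,\Delta\xi+P_4(Z,Z)$ with $|Z|\le|z_\nu|+|\nabla\xi|$, and this expression vanishes for $\xi\equiv0$. Its linearization in the direction $\zeta$ differs from $-\Delta\zeta$ by at most
\[
C\big(|\xi||\nabla^2\zeta|+|Z||\nabla\zeta|+(|\nabla^2\xi|+|Z|^2)|\zeta|\big).
\]
Let $\xi$ be bounded in $W^{2,2}_{1/2}$. By the Sobolev inequalities on unit cylinders, the $L^2_\alpha$ norm of this error on $\{t\ge\rho\}$ is at most $C(\max_\nu|z_\nu|+e^{-\rho/2})\|\zeta\|_{W^{2,2}_\alpha}$. On $\{t\le\rho\}$ everything depends continuously on $z$ and on the unknown $y$. Consequently, as $(z,y)\to(z^0,y^0)$,
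\[
\|\cF_z(y^0)\|_{L^2_{1/2}}\to0,\qquad d\cF_z(y)\to d\cF_{z^0}(y^0),
\]
where the second convergence is in operator norm for both weights $\alpha=1/2$ and $\alpha=\beta$.

Lemma~\ref{lem:newton} gives zeros $y_z=(\xi,\lambda,X)$ of $\cF_z$ with $y_z\to y^0$. Let $w=\exp_{U_z}\xi$. Assertion 1 follows from interior elliptic estimates, and assertion 2 by continuity. Integrating \eqref{eq:noether} over $\{t\le\rho\}$ and letting $\rho\to\infty$, we obtain
\[
\int\psi|X\circ w|^2=2\pi\sum_\nu\mu(\gamma_{z_\nu})(X)=0 .
\]
So $X=0$ and $w$ is harmonic. Assertion 3 follows from the convergence of the differentials for the weight $\beta$.
\end{proof}

\section{The Second Variation on the Glued Surface}\label{sec:gap}

We fix the data of Theorem~\ref{thm:C} and drop the index $k$. Put
\[
T_e=\ell_eT,\qquad\ell=\max_e\ell_e,\qquad\beta=\frac1{1000\,\ell},\qquad M=e^{T/1000},\qquad\eta=e^{-T/8}=M^{-125}.
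\]
All statements are for large $k$. Constants $C$ are independent of $k$, and $o(T)$ refers to $k\to\infty$. The approximate solutions will have error $O(\eta)$, and the linear estimates will lose only a few powers of $M$.

Let $\cJ_e$ be the space of Jacobi fields along $\gamma_e$, with a fixed norm. For $J\in\cJ_e$ write $J^\eps(t,\theta)=J(\eps t)$. We have $\eps T_e=o(T)$ and $\eps^{-1}=O(T)$. So Gronwall's inequality gives, for every subcylinder $I\subset[0,T_e]\times S^1$ of length between $1$ and $2$,
\begin{equation}\label{eq:gronwall}
e^{-o(T)}|J|\le\|J^\eps\|_{W^{1,2}(I)}\le\|J^\eps\|_{W^{2,2}(I)}\le e^{o(T)}|J| .
\end{equation}

\subsection{The Approximate Solutions}

Let $d_v$ be the degree of the vertex $v$, and define $g_0=b_1(\Gamma)+\sum_vg_1(\cN,d_v)$. Write $g=b_1(\Gamma)+\sum_vg_v$ with $g_v\ge g_1(\cN,d_v)$. At $v$, take the vector $\eps\dot\gamma_e(0)$ for each edge starting at $v$, and the vector $-\eps\dot\gamma_e(\eps T_e)$ for each edge ending at $v$. By \eqref{eq:K}, Proposition~\ref{prop:cap} applies and gives a harmonic map $w_v:\dot S_v\to\cN$, where $\dot S_v$ has genus $g_v$.

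On each end that belongs to $e$, cut off the section $\xi$ of Proposition~\ref{prop:cap} in $T_e/4-1\le t\le T_e/4$. The resulting map $\hat w_v$ equals the geodesic for $t\ge T_e/4$. Truncate the two ends that belong to $e$ at $t=T_e$ and identify them by $(t,\theta)\sim(T_e-t,-\theta)$. This gives a closed oriented surface $\Sigma$ of genus $g$. It carries a family of metrics $h_\lambda$, where $\lambda\in\R^q$ now collects the parameters of all vertices. The number $q$ is bounded.

Let $S_v'\subset\dot S_v$ be the part where $t\le3T_e/4$ on each end. The maps $\hat w_v|_{S_v'}$ fit together to a smooth map $U:\Sigma\to\cN$, which equals $\gamma_e(\eps t)$ on $[T_e/4,3T_e/4]\times S^1$.

In case (a) let $H=\{1\}$. In case (b) let $H$ be the compact group of all $\Psi\in G$ that fix the geodesic pointwise. Let $\cM=G\times H$, with a bi-invariant metric, and let $m=(\Phi,\Psi)\in\cM$. In case (a) put $U_m=\Phi\circ U$. In case (b) put $U_m=\Phi\circ U$ on the side of the initial vertex and $U_m=\Phi\circ\Psi\circ U$ on the other side. These definitions agree on the middle half of the neck. We write $\cL_m,B_m$ for the operators of $U_m$, and
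\[
\cK_m=\{\partial_YU_m:Y\in T_m\cM\}.
\]
Let $\mathfrak m$ be the space of tuples $(X_v)$ of Killing fields such that $X_v-X_{v'}$ vanishes along $\gamma_e$ whenever $e$ joins $v$ and $v'$. If $\Phi=1$, then in both cases $\cK_m$ consists of the sections that equal $X_v\circ U_m$ on $S'_v$, with $(X_v)\in\mathfrak m$. By Proposition~\ref{prop:cap} and \eqref{eq:killing}, for $K=\partial_YU_m$ we have
\begin{equation}\label{eq:approx}
\|\tau(U_m)\|_2\le C\eta,\qquad|Y|\le C\|K\|_2,\qquad\|\cL_mK\|_2\le C\eta\|K\|_2,\qquad B_m^*K=0 .
\end{equation}
Everything is equivariant under $\Phi$, so in the linear estimates we may assume $\Phi=1$.

\subsection{Control of the Approximate Kernel}

\begin{lemma}\label{lem:obs}
For all $m\in\cM$ and all $\phi\in W^{2,2}(U_m^*T\cN)$,
\[
\dist_{L^2}(\phi,\cK_m)\le M\big(\|\cL_m\phi\|_2+|B_m^*\phi|+\eta\|\phi\|_2\big).
\]
\end{lemma}

\begin{proof}
The conclusions of Proposition~\ref{prop:cap} are preserved when $w_v$ is composed with an element of $H$. So we may take $U_m=U$. We write $\sr$ for the expression in parentheses.

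The operator $\cD_{\hat w_v}$ differs from $\cD_{w_v}$ by $O(\eta)$, so it has a bounded right inverse for the weight $\beta$. Let $\zeta$ be a compactly supported section along $\hat w_v$ such that
\begin{equation}\label{eq:orth}
\int\psi\langle\zeta,X\circ\hat w_v\rangle=0\qquad\text{for all }X\in\fg .
\end{equation}
Solve $\cD_{\hat w_v}(\xi,\lambda,X)=e^{-2\beta t}\zeta$ and pair this equation with $\zeta$. This bounds $\|\zeta\|_{L^2_{-\beta}}$, and local elliptic estimates then give
\begin{equation}\label{eq:dual}
\|\zeta\|_{W^{2,2}_{-\beta}}\le C\big(\|\cL_{\hat w_v}\zeta\|_{L^2_{-\beta}}+|B_{\hat w_v}^*\zeta|\big).
\end{equation}

Pull $\phi$ back to $S_v'$. Choose $X_v\in\fg$ such that $\phi_v=\phi-X_v\circ U$ satisfies \eqref{eq:orth}. Then $|X_v|\le C\|\phi\|_2$, so \eqref{eq:killing} gives
\[
\|\cL_{\hat w_v}\phi_v\|_{L^2(S_v')}+|B^*_{\hat w_v}\phi_v|\le C\sr .
\]
Let $\zeta_v$ be obtained by cutting off $\phi_v$ in the cylinder $I=[3T_e/4-1,3T_e/4]\times S^1$ of each end. Put $\mathsf n=\sum_v\|\zeta_v\|_{W^{2,2}_{-\beta}}$. By \eqref{eq:dual},
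\begin{equation}\label{eq:n}
\mathsf n\le C\sr+C\sum_{\rm ends}e^{-3\beta T_e/4}\|\phi_v\|_{W^{1,2}(I)} .
\end{equation}

Consider one end, and let $v'$ be the vertex of the opposite end; for a loop $v'=v$. Seen from the opposite end, $I$ lies at distance $T_e/4$. Hence $\|\phi_{v'}\|_{W^{1,2}(I)}\le Ce^{\beta T_e/4}\mathsf n$. On the middle half of the neck,
\[
\phi_v-\phi_{v'}=J_e^\eps,\qquad J_e=(X_{v'}-X_v)\circ\gamma_e\in\cJ_e .
\]
Applying \eqref{eq:gronwall} at the centre of the neck, we get
\begin{equation}\label{eq:Je}
|J_e|\le e^{\beta T_e/2+o(T)}\,\mathsf n .
\end{equation}
By \eqref{eq:gronwall} again, $\|J_e^\eps\|_{W^{1,2}(I)}$ obeys the same bound. The last term of \eqref{eq:n} is therefore at most $e^{-\beta T/4+o(T)}\mathsf n$, and so $\mathsf n\le C\sr$.

Finally, $\mathfrak m$ is the kernel of the linear map $(X_v)\mapsto(J_e)$, which does not depend on $k$. By \eqref{eq:Je}, the tuple $(X_v)$ is within $e^{\beta\ell T/2+o(T)}\sr$ of $\mathfrak m$. The $L^2$ norm of $\phi_v$ up to the centres of the necks is at most $Ce^{\beta\ell T/2}\sr$. Since $\Sigma$ has area $O(T)$ and $e^{\beta\ell T}=M$, the lemma follows.
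\end{proof}

\subsection{A Spectral Gap}

For $\kappa\in\R$ consider the functional
\begin{equation}\label{eq:functional}
\mathcal E(u,\lambda)=E(u,h_\lambda)-E(U,h_\lambda)+\frac\kappa2|\lambda|^2 .
\end{equation}
If $(u,\lambda)$ is a critical point, then $u$ is harmonic for $h_\lambda$. We have $E(U_m,h_\lambda)=E(U,h_\lambda)$ for all $m$. So, in the chart $\exp_{U_m}$, the gradient of $\mathcal E$ at the origin is $(-\tau(U_m),0)$, and its Hessian is
\[
\cA_m(\phi,\lambda)=(\cL_m\phi+B_m\lambda,\ B_m^*\phi+\kappa\lambda).
\]
Let $\cA_m^\perp$ be the compression of $\cA_m$ to $\cK_m^\perp\times\R^q$, where $\cK_m^\perp$ is the $L^2$-orthogonal complement. It is self-adjoint with compact resolvent. By \eqref{eq:approx},
\begin{equation}\label{eq:compress}
\|(\cA_m-\cA_m^\perp)(\phi,\lambda)\|\le C\eta\|\phi\|_2\qquad\text{for }\phi\in\cK_m^\perp .
\end{equation}
Here and below $\|\cdot\|$ is the norm of $L^2\times\R^q$.

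\begin{proposition}\label{prop:gap}
There is $\kappa\in\{0,\dots,q\}$ such that, for every $m\in\cM$, the operator $\cA_m^\perp$ is invertible and
\[
\|\phi\|_{W^{2,2}}+|\lambda|\le M^4\|\cA_m^\perp(\phi,\lambda)\|\qquad\text{for }\phi\in W^{2,2}\cap\cK_m^\perp,\ \lambda\in\R^q .
\]
\end{proposition}

It is essential that one value of $\kappa$, and hence one functional, works for all $m$.

\begin{proof}
\textbf{Claim 1.} For some $\kappa\in\{0,\dots,q\}$, the operator $\cA_1^\perp$ at $m=1$ has no eigenvalue in $[-c_0M^{-2},c_0M^{-2}]$, where $c_0>0$ is independent of $k$.

Otherwise, for each $\kappa$ there is a unit eigenvector $y_\kappa=(\phi_\kappa,\lambda_\kappa)$ whose eigenvalue $\omega_\kappa$ lies in this interval. By \eqref{eq:compress},
\[
\|\cL_1\phi_\kappa\|_2+|B_1^*\phi_\kappa|\le C|\lambda_\kappa|+CM^{-2}\|\phi_\kappa\|_2 .
\]
Lemma~\ref{lem:obs} gives $\|\phi_\kappa\|_2\le CM|\lambda_\kappa|$. Hence $|\lambda_\kappa|^2\ge c_1M^{-2}$, with $c_1>0$ independent of $c_0\le1$. The symmetry of the operators gives
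\[
(\kappa-\kappa')\,\lambda_\kappa\cdot\lambda_{\kappa'}=(\omega_\kappa-\omega_{\kappa'})\langle y_\kappa,y_{\kappa'}\rangle .
\]
So $|\lambda_\kappa\cdot\lambda_{\kappa'}|\le2c_0M^{-2}$ for $\kappa\ne\kappa'$. If $2qc_0<c_1$, the Gram matrix of the $q+1$ vectors $\lambda_\kappa\in\R^q$ is strictly diagonally dominant, which is impossible. This proves Claim 1.

\medskip
Fix this $\kappa$. Split an arbitrary section $\phi$ along $U$ into its components in $\cK_1$ and $\cK_1^\perp$. Claim 1 and \eqref{eq:approx} give
\begin{equation}\label{eq:lambda1}
|\lambda|\le CM^2\big(\|\cA_1(\phi,\lambda)\|+\eta\|\phi\|_2\big).
\end{equation}

\noindent\textbf{Claim 2.} For every $m$ and every $(\phi,\lambda)$,
\[
|\lambda|\le e^{o(T)}M^2\,\sr,\qquad\text{where }\sr=\|\cA_m(\phi,\lambda)\|+\eta\|\phi\|_{W^{2,2}} .
\]

Only case (b), with $m=(1,\Psi)$, needs a proof. We drop the index $e$ from $\gamma$ and $\cJ$. The geodesic $\gamma$ is horizontal by \eqref{eq:K}. We shall transform $\phi$ into a section along $U$ and apply \eqref{eq:lambda1}.

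On the middle half of the neck $B_m\lambda=0$, and in a parallel frame
\[
\cL_m=-\partial_t^2-\partial_\theta^2-\eps^2\Rm(\cdot,\dot\gamma)\dot\gamma .
\]
This operator commutes with taking the angular mean $\bar\phi$. Put $\phi^\circ=\phi-\bar\phi$ and $f(t)=(e^{-|t-T_e/2|/2}-\eta)_+$. The function $f$ is supported in the middle half, and $|f'|\le(f+\eta)/2$. Pair $\cL_m\phi^\circ$ with $f^2\phi^\circ$, and use $\|\partial_\theta(f\phi^\circ)\|_2\ge\|f\phi^\circ\|_2$. We get
\[
(1-C\eps^2)\|f\phi^\circ\|_2^2\le\sr\,\|f\phi^\circ\|_2+\|f'\phi^\circ\|_2^2 ,
\]
and hence $\|f\phi^\circ\|_2\le C\sr$. Let $J\in\cJ$ be such that $J^\eps$ has the same Cauchy data as $\bar\phi$ at $t=T_e/2$. Let $I_0=[T_e/2-1,T_e/2+1]\times S^1$. Interior estimates for $\phi^\circ$ and the ordinary differential equation for $\bar\phi$ give
\[
\|\phi-J^\eps\|_{W^{2,2}(I_0)}\le C\sr .
\]

Next, integrate $\langle\cL_m\phi+B_m\lambda,X\circ U_m\rangle$ over one of the two components into which the circle $t=T_e/2$ divides $\Sigma$. By Green's formula and \eqref{eq:killing}, the boundary term is $O(T^{1/2}\sr|X|)$. Up to sign, this boundary term is $2\pi\eps\,W(J,X\circ\gamma)$, where
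\[
W(J,\tilde J)=\langle J',\tilde J\rangle-\langle J,\tilde J'\rangle
\]
is the Wronskian. So $J$ is within $e^{o(T)}\sr$ of an element $J_0$ of
\[
\cJ_0=\{J\in\cJ:W(J,X\circ\gamma)=0\text{ for all }X\in\fg\}.
\]
By \eqref{eq:gronwall},
\[
\|\phi-J_0^\eps\|_{W^{2,2}(I_0)}\le e^{o(T)}\sr,\qquad|J_0|\le e^{o(T)}(\|\phi\|_{W^{2,2}}+\sr).
\]
By Lemma~\ref{lem:principal} there is $X\in\fg$ with $\Psi_*^{-1}J_0=J_0+X\circ\gamma$. We can take $|X|\le C|J_0|$, so that $\eta|X|\le e^{o(T)}\sr$.

Define a section $\tilde\phi$ along $U$ as $\phi$ on the initial side of $I_0$ and as $\Psi_*^{-1}\phi-X\circ U$ on the other side, interpolating with a cutoff in $I_0$. On $I_0$ the two expressions differ by
\[
(\phi-J_0^\eps)-\Psi_*^{-1}(\phi-J_0^\eps),
\]
which has $W^{2,2}$ norm at most $e^{o(T)}\sr$. By equivariance and \eqref{eq:killing}, it follows that
\[
\|\cA_1(\tilde\phi,\lambda)\|+\eta\|\tilde\phi\|_2\le e^{o(T)}\sr .
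\]
Now \eqref{eq:lambda1} proves Claim 2.

\medskip
Finally let $\phi\in\cK_m^\perp$. We have $\|\cL_m\phi\|_2+|B_m^*\phi|\le C(\sr+|\lambda|)$. Lemma~\ref{lem:obs}, the elliptic estimate and Claim 2 give
\[
\|\phi\|_{W^{2,2}}+|\lambda|\le e^{o(T)}M^3\sr\le e^{o(T)}M^3\big(\|\cA_m^\perp(\phi,\lambda)\|+C\eta\|\phi\|_{W^{2,2}}\big).
\]
The last term is absorbed. An injective self-adjoint operator with compact resolvent is invertible, so the proof is complete.
\end{proof}

\section{Proof of the Main Theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
We keep the notation of Section~\ref{sec:gap}. The maps $U_m$ are uniformly bounded in $C^2$. By \eqref{eq:structure}, the gradient of \eqref{eq:functional} in the chart $\exp_{U_m}$ is a map $W^{2,2}\times\R^q\to L^2\times\R^q$ whose second derivative is bounded by $C$ on a ball of fixed radius. Restrict this map to $\cK_m^\perp\times\R^q$ and project its values to the same subspace. We apply Lemma~\ref{lem:newton} with $K=M^4$ and with radius a small multiple of $M^{-4}$. This is possible by Proposition~\ref{prop:gap}, since $\eta M^8\to0$.

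We obtain $\xi_m\in\cK_m^\perp$ and $\lambda_m$ such that, with $u_m=\exp_{U_m}\xi_m$,
\begin{equation}\label{eq:reduced}
\cG_{U_m}(\xi_m,\lambda_m)\in\cK_m,\qquad\partial_\lambda\mathcal E(u_m,\lambda_m)=0,\qquad
\|\xi_m\|_{W^{2,2}}+|\lambda_m|\le CM^4\eta\le e^{-T/9}.
\end{equation}
By uniqueness and the implicit function theorem, $(\xi_m,\lambda_m)$ depends smoothly on $m$.

The manifold $\cM$ is closed, so the function $m\mapsto\mathcal E(u_m,\lambda_m)$ has a critical point $m$. At this point write $\cG_{U_m}(\xi_m,\lambda_m)=K=\partial_YU_m$, and extend $Y$ to a left-invariant field on $\cM$. We have $\partial_Yu_m=\mathsf aK+\mathsf b\nabla_Y\xi_m$. Differentiating the function in the direction $Y$ and using \eqref{eq:reduced} gives
\[
0=\int\big\langle K,\ \mathsf b^{-1}\mathsf aK+\nabla_Y\xi_m\big\rangle .
\]
Differentiating the identity $\int\langle\xi_m,\partial_YU_m\rangle=0$ gives
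\[
\Big|\int\langle K,\nabla_Y\xi_m\rangle\Big|=\Big|\int\langle\nabla_Y\partial_YU_m,\xi_m\rangle\Big|\le CT\|\xi_m\|_\infty|Y|^2 .
\]
Since $\mathsf b^{-1}\mathsf a=1+O(|\xi_m|)$ and $|Y|\le C\|K\|_2$, we conclude that $\|K\|_2^2\le CTe^{-T/9}\|K\|_2^2$. Hence $K=0$, and $u_m$ is harmonic for $h_{\lambda_m}$.

Write $m=(\Phi,\Psi)$, and set $u_k=\Phi^{-1}\circ u_m$ and $\Sigma_k=(\Sigma,h_{\lambda_m})$. The tension of $U_m$ is $O(\eta)$ in every $C^i$ norm. So \eqref{eq:reduced} and elliptic regularity give $\|\xi_m\|_{C^i}\le C_ie^{-T/9}$. Recall that $\Psi$ fixes the geodesic and that $t_*\le\ell T/2$. Both assertions of the theorem now follow from Proposition~\ref{prop:cap}, with $c=1/(5\ell)$. The geodesics and the sequences $\eps_k,T_k$ affect only how large $k$ has to be.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The necessity in assertion 1 follows from \eqref{eq:fluxlim}. For assertion 2, apply Theorem~\ref{thm:C} to a single loop, with $\ell_e=1$ and $\eps_k=1/T_k$. Both \eqref{eq:K} and (a) hold automatically.

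If $\gamma$ is horizontal and its extension meets a principal orbit, apply Theorem~\ref{thm:C} in the same way, in case (b). By Lemma~\ref{lem:dense}, an arbitrary horizontal $\gamma$ is a limit of such geodesics $\gamma^i$. For each $i$ take a term of the corresponding sequence whose neck has conformal length at least $i$. The bounds in Theorem~\ref{thm:C} do not depend on $i$. So a subsequence of these maps is a bounded sequence whose only neck converges to $\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Assume (i). In a sequence of compact type, all necks have zero flux. By \eqref{eq:neck} and Lemma~\ref{lem:decay}, applied on $P_k^{j,\rho}$, we get $\Lambda^j=0$. This is (ii). The same lemma shows that on each neck $u_k$ is within $Ce^{-t_*/2}$ of a constant, together with its gradient. So Lemma~\ref{lem:upper} gives (v).

The implication (ii)$\Rightarrow$(iii) is trivial, and (iii)$\Rightarrow$(iv) is \eqref{eq:finite}.

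Assume now that $\cN$ is not homogeneous. The orbits of $G$ are compact and $\cN$ is connected, so every orbit has positive codimension. Let $\gamma$ be a unit speed geodesic normal to a principal orbit. Apply Theorem~\ref{thm:C} in case (b), with $\ell_e=1$, $\eps_k=1/k$ and $T_k=k^2$. This gives a bounded sequence of compact type, and $\mathsf e=\pi$ by \eqref{eq:loss}. Thus (iv) fails.

If moreover $\pi_1(\cN)$ is finite, Lemma~\ref{lem:index} provides horizontal segments $\gamma^i:[0,1]\to\cN$ that start on a principal orbit and have index at least $i$. Apply Theorem~\ref{thm:C} to $\gamma^i$ with $\eps_k=1/T_k$. By Lemma~\ref{lem:lower}, we can select a term of index at least $i$ whose neck has conformal length at least $i+|\dot\gamma^i|^2$. The selected maps have bounded energy, and their thick parts lie in one precompact family. A subsequence is a bounded sequence of compact type with unbounded index. Thus (v) fails.
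\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Assume (i). By the compactness of the unit tangent bundle, there is $L$ such that every geodesic segment of length $L$ has positive index. Suppose that a neck has infinite length. After trimming its ends, we may assume that Lemma~\ref{lem:decay} applies on all of $[0,T_k]\times S^1$. The Hopf differential is holomorphic, so
\[
\alpha_k=\frac1{2\pi}\int_{\{t\}\times S^1}\big(|\partial_tu_k|^2-|\partial_\theta u_k|^2\big)\,d\theta
\]
does not depend on $t$. Lemma~\ref{lem:decay} gives $\big||\partial_tu_k|^2-\alpha_k\big|\le Ce^{-t_*/2}$. Along a subsequence we therefore have $T_k|\alpha_k|^{1/2}\to\infty$ and $\alpha_k>0$.

Put $\eps_k=\alpha_k^{1/2}$ and $v_k(s,\theta)=u_k(T_k/2+s/\eps_k,\theta)$. Locally uniformly on $\R\times S^1$, we have $|\partial_sv_k|\to1$, while $\eps_k^{-1}\partial_\theta v_k$, $\partial_s\partial_\theta v_k$ and $\eps_k^{-2}\partial_\theta^2v_k$ tend to zero. By the harmonic map equation, a subsequence of $v_k$ converges in $C^1_{\rm loc}$ to a unit speed geodesic defined on $\R$. It contains arbitrarily many disjoint segments of length $L$. So $\Ind(u_k)$ is unbounded by Lemma~\ref{lem:lower}. This proves (ii), and (iii) follows from (ii) by \eqref{eq:finite}.

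If (i) fails, let $\gamma:\R\to\cN$ be a unit speed geodesic without conjugate points. Apply Theorem~\ref{thm:C} to a single loop, with $\ell_e=1$, $\eps_k=1/k$ and $T_k=k^2$. The resulting bounded sequence has $\mathsf e=\pi$. Its index is bounded by \eqref{eq:main} and Lemma~\ref{lem:upper}. So (iii) fails.
\end{proof}

\begin{remark}
If $\fg=0$, the neck in the last example can be taken separating. This applies to any metric on $S^2$ without Killing fields that has a closed geodesic in a region of negative curvature. So a simply connected target, a separating collar and a bound on the Morse index together do not imply the energy identity.
\end{remark}

\section{Appendix}

\subsection{Horizontal Geodesics and Principal Orbits}

For $p\in\cN$ let $\nu_p$ be the normal space of the orbit $Gp$. A geodesic through $p$ is horizontal exactly when its velocity at $p$ lies in $\nu_p$. We use the slice theorem and the principal orbit theorem \cite{Bre}. In particular, the union of the principal orbits is open and dense, and at each of its points the isotropy group acts trivially on $\nu_p$.

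\begin{lemma}\label{lem:dense}
For every $p$, the vectors $z\in\nu_p$ for which $\gamma_z$ meets a principal orbit are dense in $\nu_p$.
\end{lemma}

\begin{proof}
If $O$ is a nonempty open subset of a small ball about $0\in\nu_p$, then $G\cdot\exp_p(O)$ is open in $\cN$. So $\exp_p(O)$ meets a principal orbit. The set of vectors in question is invariant under scaling.
\end{proof}

\begin{lemma}\label{lem:principal}
Let $\gamma$ be a horizontal geodesic that meets a principal orbit, and let $\Psi\in G$ fix $\gamma$ pointwise. Let $\cJ_0$ be the space of Jacobi fields $J$ with $W(J,X\circ\gamma)=0$ for all $X\in\fg$. For every $J\in\cJ_0$, the field $\Psi_*J-J$ is the restriction of a Killing field to $\gamma$.
\end{lemma}

\begin{proof}
For $X,X'\in\fg$ we have $W(X\circ\gamma,X'\circ\gamma)=\langle[X,X'],\dot\gamma\rangle=0$. So the restrictions of Killing fields form a subspace of $\cJ_0$. Both this subspace and $\cJ_0$ are preserved by $\Psi_*$.

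Let $p=\gamma(s_0)$ lie on a principal orbit. After subtracting a Killing field, we may assume $J(s_0)\in\nu_p$. The field $\tilde J=\Psi_*J-J\in\cJ_0$ then vanishes at $s_0$. The definition of $\cJ_0$ gives $\tilde J'(s_0)\in\nu_p$. On the other hand, $\tilde J'(s_0)=(d\Psi-1)J'(s_0)$ is orthogonal to $\nu_p$, because $d\Psi$ is an orthogonal map that fixes $\nu_p$ pointwise. Hence $\tilde J=0$.
\end{proof}

\subsection{Horizontal Geodesics of Large Index}

The following is an adaptation of Serre's argument for geodesics between two points.

\begin{lemma}\label{lem:index}
If $\pi_1(\cN)$ is finite and $\cN$ is not homogeneous, then there are geodesic segments of arbitrarily large index that start orthogonally from a principal orbit.
\end{lemma}

\begin{proof}
Let $\tilde\cN$ be the universal cover, which is compact. Let $O\subset\tilde\cN$ be a component of the preimage of a principal orbit, so that $\dim O<n$. Choose a point $x\notin O$ that is not focal for $O$. The space $F$ of paths from $O$ to $x$ is the homotopy fibre of the inclusion $O\to\tilde\cN$.

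Suppose that $H_i(F;\Z_2)$ vanishes for large $i$, and let $i_0$ be the top degree in which it is nonzero. In the Serre spectral sequence the term $E^2_{n,i_0}\ne0$ survives. So $H_{n+i_0}(O;\Z_2)\ne0$, which contradicts $\dim O<n$.

By Morse theory on $F$ \cite{BS,Mil}, there are geodesics from $O$ to $x$, orthogonal to $O$, whose index as critical points on $F$ is arbitrarily large. Fixing the initial point lowers the index by at most $\dim O$. The projections of these geodesics to $\cN$ have the required properties.
\end{proof}

\end{document}
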